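\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\def\dhash{{d^\#}}
\def\ddhash{{dd^\#}}
\def\w{\wedge}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\PP{{\mathcal P}}
\def\HH{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\eps{\epsilon}
\def\Val{\mathrm{Val}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic superforms and valuations]{Harmonic superforms and valuations on convex bodies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous translation invariant valuation on convex bodies is represented by exactly one harmonic superform. For smooth valuations this is the Hodge theorem conjectured by Berndtsson. In general it gives a version of his representation formula that needs neither smoothness nor monotonicity.
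\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Superforms are differential forms on $\C^n$ whose coefficients depend only on the real part of the variable. Their calculus goes back to Lagerberg, \cite{Lagerberg}, and was used by Berndtsson, \cite{B}, to describe translation invariant valuations. Let $h_K$ be the support function of a convex body $K$ and put $\omega_K=\ddhash h_K$. Berndtsson's representation theorems say that a valuation $\theta$ of degree $p$ which is either smooth or monotone can be written
\be\label{basicformula}
\theta(K)=\int\omega_K^p\w\Omega
\ee
with a unique strongly homogeneous $\Omega$. The hypotheses are what gives the product a meaning: $\Omega$ is smooth in the first case and weakly positive in the second. In \cite[Section 15.1]{B} he also proposes to regard all closed, strong forms satisfying (\ref{basicformula}) as a cohomology class. He conjectures that for smooth $\theta$ this class contains exactly one form that is harmonic for a given K\"ahler metric $\ddhash\phi$, regular at infinity, and he treats the case $p=n-1$.

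In this paper we prove the conjecture in all degrees, and show that the smoothness of $\theta$ can be dropped (Theorem \ref{main}). {\it Every continuous translation invariant valuation is given, on all convex bodies, by (\ref{basicformula}) with a unique harmonic $\Omega$.} The integral is in general an improper one, and no growth condition is needed for the uniqueness. It converges absolutely in the two cases covered by \cite{B}, and $\Omega$ is regular at infinity precisely when $\theta$ is smooth. We take regularity of the metric to include that it stays positive definite at infinity. Without this the conjecture is false in every degree $0<p<n$ (Proposition \ref{degenerate}).

For continuous valuations of degree $n-1$ there is an integral formula due to McMullen, \cite{McMullen}. In general degree one knows from Goodey and Weil, \cite{GW}, and Alesker and Faifman, \cite{AF}, that a continuous valuation is determined by a distribution or a closed current, but these are evaluated on smooth bodies only. One also knows from Alesker's solution of McMullen's conjecture, \cite{Alesker}, sharpened by Knoerr, \cite{Knoerr}, and van Handel, that $\theta$ is a limit of linear combinations of mixed volumes. Such approximations are far from unique. Here $\theta$ is computed from a single smooth form, which depends linearly on $\theta$ and is characterized by a differential equation.

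The motivation for the conjecture was to get an approach to the Hodge-Riemann relations for valuations. These were proved by Kotrbat\'y and Wannerer, \cite{KW}, for the ball and by Bernig, Kotrbat\'y and Wannerer, \cite{BKW}, in general, by elliptic theory and a deformation to the ball. For one reference body they do follow from our theorem as in K\"ahler geometry, with the Hodge-Riemann form appearing as an $L^2$-norm (Corollary \ref{HR}).

After two sections of notation and statements, we show in Section \ref{charts} that harmonicity of strong forms is invariant under projective changes of chart. Infinity thereby becomes an ordinary boundary, and in Section \ref{bvp} we show that the resulting boundary value problem is elliptic. Existence for smooth valuations is proved in Section \ref{existence} by approximation with complete metrics, a standard device (see \cite{Demailly}); complete K\"ahler metrics were applied to mixed volumes by Wang, \cite{Wang}. The passage to continuous valuations and arbitrary bodies occupies Sections \ref{estimate} and \ref{proof}. The difficulty there is that the norm of a valuation is not one of the usual norms on its current, so the standard mapping properties of Poisson operators do not apply. We show that, in this norm, contracting the current with a vector costs no more than differentiating it, and that the Poisson operator has order zero even when contractions are counted as derivatives.

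To sum up, what we believe to be new is Theorem \ref{main} (apart from the smooth case of degree $n-1$), the estimate in Lemma \ref{key} and the two counterexamples in Section \ref{last}. The homogeneous extension behind our charts is from \cite{B}, and the integration over sections in Lemma \ref{key} is Alesker's push-forward, \cite{AleskerFourier}. Giving an order to algebraic operations on forms is familiar from analysis on supermanifolds, cf. \cite{Getzler}.

\section{Superforms, valuations and some conventions.}

Throughout, $1\leq p\leq n-1$ and $k=n-p$. A superform is an expression $\sum\alpha_{IJ}(x)dx_I\w d\xi_J$, of bidegree $(|I|,|J|)$. We write $\iota_i$ and $\iota_i^\#$ for contraction with $\partial/\partial x_i$ and $\partial/\partial\xi_i$, and put
$$
d=\sum dx_i\w\partial_i,\qquad \dhash=\sum d\xi_i\w\partial_i,\qquad T=\sum dx_i\w\iota_i^\#.
$$
The integral of $f\,dx_1\w d\xi_1\w\dots\w dx_n\w d\xi_n$ is $\int f dx$. Linear maps act on $\xi$ in the same way as on $x$. The one exception is the dilation $F_R(x,\xi)=(Rx,\xi)$, which preserves integrals and satisfies $F_R^*\omega_K=\omega_K$. A {\it cut-off function} is any $\chi\in C_c^\infty(\R^n)$ that equals 1 near the origin, and $\chi_R(x)=\chi(x/R)$.

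A $(j,j)$-form is {\it strong} if it is annihilated by $T$. We use the following facts from \cite{B}.

1. A form is strong if and only if it is at each point a linear combination of elementary forms $\alpha_1\w\alpha_1^\#\w\dots\w\alpha_j\w\alpha_j^\#$. Strong forms are therefore invariant under the complex structure $J$, so they are $\dhash$-closed if they are closed. The Hodge star of a strong form is strong. A strong form is determined by its products with $n-j$ symmetric $(1,1)$-forms with constant coefficients. (Theorem 3.1 and Lemmas 3.2, 3.3.)

2. A form is {\it weakly positive} if its products with elementary forms of complementary degree are nonnegative. If it is also strong, its coefficients are bounded by a constant times its trace. (Lemma 3.6.)

3. Products $\ddhash\psi_1\w\dots\w\ddhash\psi_j$ with $\psi_i$ convex are well defined, and weakly continuous under locally uniform convergence. If $j=n$ and $\psi_i(Rx)/R\to h_{K_i}(x)$, the integral is $n!V(K_1,\dots,K_n)$, where $V$ is the mixed volume. The map $K\to\omega_K^p$ is a translation invariant valuation. (Theorems 4.2, 5.1, 15.3 and Section 6.)

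We call $K$ {\it smooth} if $h_K$ is smooth outside the origin. Let $\Val_p$ be the Banach space of continuous translation invariant valuations of degree $p$, where $\|\theta\|$ is the supremum of $|\theta(K)|$ over all $K$ in the unit ball. A valuation is {\it smooth} if $g\to\theta(g^{-1}\cdot)$ is a smooth map from $GL(n,\R)$ to $\Val_p$. Convolution on the group shows that smooth valuations are dense, and that monotone valuations are limits of smooth monotone ones. By the theorem of Alesker, Knoerr and van Handel, \cite{Knoerr}, a smooth valuation is a finite sum
\be\label{finitesum}
\theta(K)=n!\sum c_iV(K[p],A^i_1,\dots,A^i_k)
\ee
with smooth bodies $A^i_j$. Its strongly homogeneous form is
\be\label{homform}
\Omega_\theta=\sum c_i\,\omega_{A^i_1}\w\dots\w\omega_{A^i_k}\quad\text{on }\R^n\setminus\{0\}.
\ee
By \cite[Theorems 15.8 and 15.10]{B}, a valuation given by a smooth strongly homogeneous form is smooth, and $\Omega_\theta$ is weakly positive if $\theta$ is monotone.

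\section{Harmonic representatives.}

Let $\phi$ be a smooth function on $\R^n$ with positive definite Hessian, so that $\omega=\ddhash\phi$ is a K\"ahler form on $\C^n$. As in \cite{B}, $\phi$ is {\it regular} if
$$
\Phi(x_0,x)=x_0\phi(x/x_0)
$$
extends smoothly to $\{x_0\geq0\}\setminus\{0\}$. We say that $\phi$ is {\it admissible} if in addition the Hessian of $\Phi$ still has rank $n$ when $x_0=0$. The simplest example is $\phi=(1+|x|^2)^{1/2}$.

\begin{df}
Let $\Omega$ be a smooth, closed and strong $(k,k)$-form on $\R^n$. It is {\it harmonic} if $d^*\Omega=0$ for the metric $\omega$. It {\it represents} $\theta$ if
\be\label{represents}
\theta(K)=\lim_{R\to\infty}\int\chi_R\,\omega_K^p\w\Omega
\ee
for all convex bodies $K$ and all cut-off functions $\chi$.
\end{df}

A closed and coclosed current is smooth, and (\ref{basicformula}) with an absolutely convergent integral implies (\ref{represents}). The next theorem therefore contains Berndtsson's conjecture.

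\begin{thm}\label{main}
Let $\phi$ be admissible and let $\theta\in\Val_p$.

(i) There is exactly one harmonic form, $H_\theta$, that represents $\theta$. For $K$ in the unit ball the convergence in (\ref{represents}) is uniform, and the integrals with $R\geq1$ are bounded by $C\|\theta\|$, where $C$ depends only on $\phi$ and $\chi$.

(ii) $H_\theta$ is regular at infinity if and only if $\theta$ is smooth.

(iii) If $\theta$ is smooth or monotone, then $\theta(K)=\int\omega_K^p\w H_\theta$ for all $K$, with an absolutely convergent integral. For monotone $\theta$, $K$ in the unit ball and $R\geq1$,
$$
\int_{|x|>R}|\omega_K^p\w H_\theta|\leq C\|\theta\|/R.
$$
\end{thm}

The notion of regular form is recalled in the next section. Since the integrals in (\ref{represents}) lie in $\Val_p$, the theorem identifies $\Val_p$ with the space of all harmonic $(k,k)$-forms for which these integrals converge uniformly, to a limit independent of $\chi$. The degrees we have left out are trivial: multiples of the volume correspond to constants, and constant valuations to multiples of $\omega^n$. By McMullen's decomposition into homogeneous parts, all continuous translation invariant valuations are thus covered. Except in Proposition \ref{degenerate}, $\phi$ is from now on admissible.

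\section{Charts at infinity.}\label{charts}

After a rotation any given direction lies in the half space $x_n>0$. There we write
$$
x=(y,1)/t,\qquad t>0,\quad y\in\R^{n-1},
$$
and we put $d\tau=\dhash t$, $d\eta_i=\dhash y_i$ in the calculus of superforms in the variables $(t,y)$. To a superform $\alpha$ in $x$ we associate the superform $\tilde\alpha$ in $(t,y)$ obtained from the substitution
$$
x_i\to x_i(t,y),\qquad dx_i\to dx_i(t,y),\qquad d\xi_i\to t\,\dhash x_i(t,y)=d\eta_i-x_id\tau,
$$
where $d\eta_n=0$. This is the homogeneous extension of \cite[Theorem 9.1]{B}, restricted to $x_n=1$. Accordingly, $\alpha$ is {\it regular} in the sense of \cite{B} if $\tilde\alpha$ is smooth up to $t=0$ in every such chart.

\begin{lma}\label{invariance}
The substitution and its inverse preserve strong forms, and closed strong forms. We have $\widetilde{\ddhash f}=\ddhash(tf)$ for functions $f$, and $\int\alpha=\int t\tilde\alpha$ for $(n,n)$-forms supported in the chart. On $(j,j)$-forms, the pointwise norm and the Hodge star of $\omega$ correspond to those of $\tilde\omega$. In particular, $\tilde\Omega$ is harmonic for $\tilde\omega$ if $\Omega$ is harmonic for $\omega$.
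\end{lma}
\begin{proof}
Elementary forms correspond to elementary forms. Checking on generators we get $d\tilde\alpha=\widetilde{d\alpha}+d\tau\w\widetilde{T\alpha}$. This gives the claim on closed forms and, with $\alpha=\dhash f$, the formula for $\ddhash f$. The Jacobian of $x(t,y)$ is $\pm t^{-n-1}$, so the coefficient of an $(n,n)$-form gets multiplied by $t^nt^{-2n-2}$, which gives the formula for integrals.

Write $\omega=\sum e_i\w e_i^\#$ at a point, and put $e_i'=t^{1/2}\tilde e_i$. The substitution sends $e_i$ to $t^{-1/2}e_i'$ and $e_i^\#$ to $t^{1/2}(e_i')^\#$. Hence the $e_i'$ are orthonormal for $\tilde\omega$, and on $(j,j)$-forms the powers of $t$ cancel. Finally, $\Omega$ is harmonic if and only if the two strong forms $\Omega$ and $*\Omega$ are closed.
\end{proof}

From now on we omit the tildes. In a chart $\omega=\ddhash\Phi(t,y,1)$, which is a K\"ahler metric up to and including $t=0$. Regular $(j,j)$-forms therefore have bounded norm. We call a form {\it tangential} if it contains neither $dt$ nor $d\tau$, and write
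$$
\Omega=A+dt\w B+d\tau\w B'+dt\w d\tau\w\Gamma
$$
with tangential $A,B,B',\Gamma$. If $\Omega$ is strong, so are $A$ and $\Gamma$. The components of $F_R^*\Omega$ are
$$
A_R=A(t/R),\quad B_R=R^{-1}B(t/R),\quad B'_R=R^{-1}B'(t/R),\quad \Gamma_R=R^{-2}\Gamma(t/R).
$$
The current $\omega_K=\ddhash h_K(y,1)$ is tangential and independent of $t$. Hence, if $\psi$ is supported in the chart,
\be\label{slices}
\int\psi\,\omega_K^p\w\Omega=\int_0^\infty t\,dt\int_{\R^{n-1}}\psi\,\Gamma(t)\w\omega_K^p.
\ee

The {\it boundary value} of $\Omega$ is $\Omega^\circ=\lim_{R\to\infty}F_R^*\Omega$, if the limit exists in the sense of distributions on $\R^n\setminus\{0\}$. If $\Omega$ is a continuous function of $t\geq0$ with values in distributions in $y$, then $\Omega^\circ=A(0)$.

We next attach a boundary value to each continuous valuation; this is the embedding of \cite{GW} and \cite{AF} in the present notation. Let $\Omega_0$ be a closed strong $(k,k)$-current on $\R^n\setminus\{0\}$, with distribution coefficients, which is tangential and independent of $t$ in each chart. For smooth 1-homogeneous $f_i$ put
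$$
\langle\Omega_0;f_1,\dots,f_p\rangle=\int f_1\,\ddhash\chi\w\ddhash f_2\w\dots\w\ddhash f_p\w\Omega_0.
$$
If $f_1$ is supported over a compact set of $y$ in one chart, then, since $\int_0^\infty(t\chi)_{tt}dt=1$,
\be\label{localpairing}
\langle\Omega_0;f_1,\dots,f_p\rangle=\int_{\R^{n-1}}f_1\,\ddhash f_2\w\dots\w\ddhash f_p\w\Omega_0,
\ee
where $f_i=f_i(y,1)$ on the right. By a partition of unity and integration by parts, the pairing is independent of $\chi$ and symmetric. Taking $f_2,\dots,f_p$ to be quadratic polynomials in $y$ on the support of $f_1$, we recover from it all coefficients of $\Omega_0$. The same computation shows that for such $f_1$
\be\label{localvolume}
n!V(f_1,K_2,\dots,K_n)=\int_{\R^{n-1}}f_1\,\omega_{K_2}\w\dots\w\omega_{K_n},
\ee
first for smooth bodies and then for all bodies by continuity. Here $V$ is extended linearly to differences of support functions.

For smooth $\theta$ and $K$, Stokes' formula gives
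\be\label{evaluate}
\theta(K)=\langle\Omega_\theta;h_K,\dots,h_K\rangle.
\ee
Since $f+C\|f\|_{C^2(S^{n-1})}|x|$ is convex, polarization and (\ref{localpairing}) show that the coefficients of $\Omega_\theta$ are bounded by $C\|\theta\|$ as distributions of order two, on any compact part of a chart. Hence $\theta\to\Omega_\theta$ extends continuously to all of $\Val_p$, and (\ref{evaluate}) still holds for smooth $K$.

\begin{prop}\label{boundaryvalue}
Let $\Omega$ be smooth, closed and strong, and let $\theta\in\Val_p$. Then (\ref{represents}) holds for all $\chi$ and all smooth $K$ if and only if $\Omega^\circ$ exists and equals $\Omega_\theta$.
\end{prop}
\begin{proof}
By scaling and Stokes' formula,
\be\label{stokes}
\int\chi_R\,\ddhash f_1\w\dots\w\ddhash f_p\w\Omega=\int f_1\,\ddhash\chi\w\ddhash f_2\w\dots\w\ddhash f_p\w F_R^*\Omega,
\ee
which proves the `if' part. Conversely, (\ref{represents}) and polarization show that (\ref{stokes}) tends to $\langle\Omega_\theta;f_1,\dots,f_p\rangle$. Any test function on $\R^n\setminus\{0\}$ is a difference of cut-off functions, so by (\ref{slices}) $\Gamma_R\to0$ as a distribution in $t>0$. From $d\Omega=\dhash\Omega=0$ we get $\partial_tA=d_yB$ and $\partial_tB=d^\#_y\Gamma$. Hence
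$$
\partial_R(RB_R)=-t\,d^\#_y\Gamma_R\to0.
$$
It follows that $B_R\to0$, by symmetry that $B_R'\to0$, and then that $\partial_tA_R\to0$. Now choose $\chi$ depending only on $t$ near the support of $f_1$. Then (\ref{stokes}) shows that $\int(t\chi)''A_R\,dt\to\Omega_\theta$. Together with $\partial_tA_R\to0$ this gives $A_R\to\Omega_\theta$.
\end{proof}

For smooth $\theta$ this description of the class was indicated in \cite[Section 15.1]{B}. Notice that it does not involve the metric.

\begin{lma}\label{cohomological}
Let $\Omega$ and $\Theta$ be regular, closed and strong, of bidegrees $(k,k)$ and $(p,p)$. If $\Omega^\circ=0$, then $\int\Omega\w\Theta=0$.
\end{lma}
\begin{proof}
We have $\Theta=d\alpha$ with $\alpha=\int_0^1\delta F_s^*\Theta\,ds/s$, where $\delta=\sum x_i\iota_i$. On the support of $d\chi$, regularity gives $F_R^*\Omega=O(1/R)$ and $F_R^*\alpha=\int_0^R\delta F_s^*\Theta\,ds/s=O(\log R)$. Therefore
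$$
\int\chi_R\,\Omega\w\Theta=-\int d\chi\w F_R^*\Omega\w F_R^*\alpha\to0.
$$
\end{proof}

\section{The boundary value problem.}\label{bvp}

Let $\HH_N$ be the Banach space of harmonic $(k,k)$-forms with
$$
\|\Omega\|_N:=\sup\,(1+|x|)^{-N}|\Omega|_\omega<\infty.
$$
{\it A harmonic form that has a boundary value lies in some $\HH_N$.} Indeed, by the Banach-Steinhaus theorem the $F_R^*\Omega$ are bounded on an annulus as distributions of some fixed order. In a chart, $\Omega$ is therefore bounded by a power of $1/t$ in a fixed negative Sobolev norm on the ball of radius $t/2$ around $(t,y)$. By Lemma \ref{invariance} we have $\Delta\Omega=0$, where $\Delta=dd^*+d^*d$ is the Laplacian of the chart, and the claim follows from interior estimates after rescaling the ball.

In the rest of this section we mostly work in one chart, where $\omega$ is given by a matrix $g$. The Laplacian is smooth up to $t=0$ with scalar principal part $-\sum g^{ab}\partial_a\partial_b$. We will use the local regularity theorem for its Dirichlet problem (see \cite[Section 20.1 and Appendix B.2]{Hormander} or \cite[Chapter III]{Treves}):

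\smallskip
\noindent (D) {\it Let $U$ be smooth for $t>0$ and locally bounded by a power of $1/t$, and let $\Delta U$ be smooth up to $t=0$. Then $U$ is a smooth function of $t\geq0$ with values in distributions in $y$. If $U(0)$ is smooth, $U$ is smooth up to $t=0$.}
\smallskip

In particular every $\Omega\in\HH_N$ has a boundary value. It depends continuously on $\Omega$, by the Banach-Steinhaus theorem.

\subsection{Weights}
The endomorphisms of the (complexified) exterior algebra at a point are spanned by words in the contractions with coordinate vectors and the multiplications by coordinate differentials. We give each contraction weight $1$, multiplication by $dt$ or $d\tau$ weight $-1$, and multiplication by $dy_i$ or $d\eta_i$ weight $0$. Let $W_j$ be the span of the words of total weight at most $j$. Then $1\in W_0$ and $W_iW_j\subseteq W_{i+j}$.

\begin{lma}\label{order}
In each of the operators $d^*$, $(\dhash)^*$ and $\Delta$, the coefficient of $\partial^\alpha$ takes values in $W_{2-|\alpha|}$.
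\end{lma}
\begin{proof}
Consider sums of operators that consist of at most two of $\partial_a,\iota_a,\iota_a^\#$, followed by multiplication with a form. This class is stable under graded commutators with $d$ and $\dhash$, because such a commutator takes a contraction to a derivative or to zero. It contains $\Lambda=\sum g^{ab}\iota_b^\#\iota_a$, the adjoint of multiplication by $\omega$. By the K\"ahler identities $d^*=\pm[\Lambda,\dhash]$ and $(\dhash)^*=\pm[\Lambda,d]$, and $\Delta$ is the graded commutator of $d$ and $d^*$.
\end{proof}

Let $\A^m$ be the class of classical pseudodifferential operators in $y$ whose symbols have, for each $l$, the term of degree $l$ in $W_{m-l}$. All operators are taken properly supported in $y$. The composition formula gives $\A^m\A^{m'}\subseteq\A^{m+m'}$. If $G\in\A^m$ has order $m$ and its principal symbol has an inverse in $W_0$, the usual Neumann series therefore gives a parametrix in $\A^{-m}$.

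For a frequency $\zeta\neq0$ put $\mu=i\zeta\cdot dy-\kappa\,dt$, where $\kappa(y,\zeta)$ is the root with positive real part of
$$
g^{-1}(\mu,\mu)=0,\qquad g=g(0,y).
$$
The other root has negative real part. A Poisson symbol of degree $l$ is a polynomial in $t$ times $e^{-t\kappa}$ which is homogeneous of degree $l$ under $(t,\zeta)\to(t/\lambda,\lambda\zeta)$. A Poisson operator is an operator $a(t,y,D_y)$, where $a$ is an asymptotic sum of such symbols. If no term has degree larger than $l$, then
\be\label{symbol}
|\partial_y^\alpha\partial_\zeta^\beta a|\leq C(1+|\zeta|)^{l-|\beta|}(1+t|\zeta|)^{-M}
\ee
for any $M$, when $t\leq1$ and $y$ lies in a compact set. Let $\PP^m$ be the class of Poisson operators whose term of degree $l$ lies in $W_{m-l}$ for each $l$. Then $\PP^m\A^{m'}\subseteq\PP^{m+m'}$.

\begin{lma}
There is $P_0\in\PP^0$, with leading symbol $e^{-t\kappa}$, such that for every distribution $f$, $\Delta P_0f$ is smooth up to $t=0$ and $P_0f|_{t=0}=f$.
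\end{lma}
\begin{proof}
We follow the usual construction and keep track of the weights. Expand the coefficients in powers of $t$ and write $e^{-iy\cdot\zeta}\Delta e^{iy\cdot\zeta}\sim\sum_{j\geq0}\Delta_j$, where $\Delta_j$ raises the degree by $2-j$. Only the terms of $\Delta$ with $|\alpha|\geq2-j$ contribute to $\Delta_j$, so its coefficients lie in $W_j$ by Lemma \ref{order}. Put $a_0=e^{-t\kappa}$ and solve
$$
\Delta_0a_j=-\sum_{i=1}^j\Delta_ia_{j-i},\qquad a_j|_{t=0}=0,
$$
for a Poisson symbol $a_j$ of degree $-j$. Here $\Delta_0$ is a scalar ordinary differential operator in $t$ with constant coefficients, so by induction $a_j$ takes values in $W_j$. Take $a\sim\sum a_j$, with $a=1$ for $t=0$.
\end{proof}

\subsection{Ellipticity}
The boundary value $\Omega^\circ$ is only one of the four components of $\Omega$ at $t=0$. We now show that, up to smooth terms, it determines the other three.

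\begin{thm}\label{parametrix}
There is $P\in\PP^0$ such that, for every $N$ and every $\Omega\in\HH_N$, the form $\Omega-P\Omega^\circ$ is smooth up to $t=0$. It depends continuously on $\Omega\in\HH_N$ in the $C^\infty$-topology.
\end{thm}
\begin{proof}
Let $f=\Omega|_{t=0}$, with all its components. By (D), $\Omega-P_0f$ is smooth up to the boundary. Put
$$
Qf=(d^*P_0f)|_{t=0},\qquad Q^\#f=((\dhash)^*P_0f)|_{t=0}.
$$
Both are smooth, since $d^*\Omega=0$ and, by $J$-invariance, $(\dhash)^*\Omega=0$. By Lemma \ref{order}, $Q$ and $Q^\#$ lie in $\A^2$. Their order is 1, and their principal symbols are $-\iota_Z$ and $-\iota_Z^\#$, where $Z=g^{-1}\mu$. Since $\kappa$ is a simple root, $dt(Z)\neq0$, and we can write $Z/dt(Z)=\partial_t+v$ with $v$ tangential. Let $b$ be a scalar operator of order $-1$ with symbol $-1/dt(Z)$. With $\pi=1-dt\w\iota_t$ and $\pi^\#=1-d\tau\w\iota_t^\#$, put
$$
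G=\pi\pi^\#+dt\w bQ+\pi\,d\tau\w bQ^\#.
$$
Then $Gf-\Omega^\circ$ is smooth, and $G\in\A^0$ because $dt$ and $d\tau$ have weight $-1$. The order of $G$ is zero and its principal symbol is $1+\nu$, where
$$
\nu=dt\w\iota_v+\pi\,d\tau\w\iota_v^\#\in W_0.
$$
Since $\nu$ increases the number of factors $dt$ and $d\tau$, we have $\nu^3=0$. Hence $G$ has a parametrix $G'\in\A^0$, and we take $P=P_0G'$. The continuity follows from the closed graph theorem.
\end{proof}

Cover the sphere at infinity by relatively compact parts of finitely many charts, and let $\|\Omega^\circ\|_*$ be the norm of $\Omega^\circ$ as a distribution of order three on these sets.

\begin{cor}\label{unique}
A harmonic form with a smooth boundary value is regular, and a harmonic form with boundary value zero vanishes. If $N$ is large enough, then
\be\label{apriori}
\|\Omega\|_N\leq C\|\Omega^\circ\|_*
\ee
for all regular harmonic $\Omega$.
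\end{cor}
\begin{proof}
The first claim follows from Theorem \ref{parametrix}. If $\Omega^\circ=0$ we can then apply Lemma \ref{cohomological} with $\Theta=*\Omega$, and get $\int\Omega\w*\Omega=0$.

Choose $N\geq1$ so that $|P\Omega^\circ|\leq Ct^{-N}\|\Omega^\circ\|_*$ on the chosen parts of the charts. If (\ref{apriori}) fails there are $\Omega_j$ with $\|\Omega_j\|_N=1$ and $\|\Omega_j^\circ\|_*\to0$. A subsequence converges locally uniformly on $\R^n$. By Theorem \ref{parametrix}, $t^N|\Omega_j|\leq o(1)+Ct^N$ near infinity, so the subsequence converges in $\HH_N$. The limit has norm 1 and boundary value zero, which is impossible.
\end{proof}

\section{Smooth valuations.}\label{existence}

\begin{thm}\label{smoothcase}
For every smooth $\theta$ there is a regular harmonic form $H_\theta$ with $H_\theta^\circ=\Omega_\theta$.
\end{thm}
\begin{proof}
For a smooth body $K$ let $\psi_K$ be a smooth function that equals $h_K$ outside the unit ball. Replacing each $\omega_A$ in (\ref{homform}) by $\ddhash\psi_A$ we get a regular, closed and strong form $\Omega$ with $\Omega^\circ=\Omega_\theta$.

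We regard superforms as invariant forms on $\C^n/i\mathbb Z^n$. For $0<\eps\leq1$,
$$
\omega_\eps=\omega+\eps\sum\frac{dx_i\w d\xi_i}{1+x_i^2}
$$
is a complete K\"ahler metric there. Its potential is convex and of linear growth, so it has finite volume. Since $\omega\leq\omega_\eps\leq\omega_1$, a form which is bounded for $\omega$ is bounded in $L^2(\omega_\eps)$, and its $L^2(\omega_\eps)$-norm over $|x|>R$ tends to zero as $R\to\infty$, uniformly in $\eps$.

Let $H_\eps$ be the projection of $\Omega$ in $L^2(\omega_\eps)$ on the orthogonal complement of all $d\alpha$, where $\alpha$ is a smooth superform of bidegree $(k-1,k)$ with compact support. Then
$$
H_\eps=\Omega-\lim d\alpha_j
$$
is closed and coclosed, hence smooth. We claim that it is strong. On a complete manifold an $L^2$-form in the kernel of the Laplacian is closed and coclosed (\cite[Chapter VIII]{Demailly}), and on a K\"ahler manifold $J$ commutes with the Laplacian. Hence $JH_\eps$ is coclosed, so $(\dhash)^*H_\eps=0$. In an orthonormal frame one sees that $T$ is pointwise bounded, with adjoint $T^*=\sum d\xi_i\w\iota_i$. From $[T^*,d]=\dhash$ we get $[d^*,T]=(\dhash)^*$, so $TH_\eps$ is coclosed. But $T$ commutes with $d$, so $TH_\eps=-\lim dT\alpha_j$. Thus $TH_\eps$ is orthogonal to itself, which proves the claim.

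The norms of $H_\eps$ are bounded. By interior estimates a subsequence converges locally smoothly, as $\eps\to0$, to a form $H\in L^2(\omega)$ which is harmonic for $\omega$. Let $K$ be smooth and put $\Theta=(\ddhash\psi_K)^p$, a bounded closed form. Then $\int\Theta\w H_\eps=\int\Theta\w\Omega$, and by the uniform estimate over $|x|>R$ the same holds for $H$. By Stokes' formula, $\Theta$ can replace $\omega_K^p$ in (\ref{represents}) when $R$ is large. So $H$ and $\Omega$ give the same limits in (\ref{represents}), and $H^\circ=\Omega_\theta$ by Proposition \ref{boundaryvalue}. Finally, $H$ is regular by Corollary \ref{unique}.
\end{proof}

By (\ref{slices}), the mass of $\omega_K^p\w H_\theta$ over $|x|>R$ is $O(R^{-2})$, uniformly for $K$ in the unit ball. The formula $\theta(K)=\int\omega_K^p\w H_\theta$ holds for smooth $K$ by Proposition \ref{boundaryvalue}, and so for all $K$ by continuity. Together with Corollary \ref{unique} this completes the proof of the conjecture.

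\section{An estimate in the norm of valuations.}\label{estimate}

In this section $\theta$ is smooth and $K$ lies in the unit ball, but the constants will depend on neither. We may take $K$ smooth, since the estimates in Proposition \ref{poissonestimate} survive weak limits of $\omega_K^p$. We work in a chart, and $\iota_I\iota_J^\#$ denotes a product of tangential contractions.

\begin{lma}\label{key}
Fix $r>0$. Let $U=\{(y,s)\in\R^{n-1}\times\R^{n-1};\ |y|,|s|\leq r\}$ and $0<\eps\leq r$. Let $u(y,s)$ be any coefficient of the form
$$
\eps^{|I|+|J|}\,(\iota_I\iota_J^\#\Omega_\theta)(y+\eps s)\w\omega_K^p(y).
$$
Then $|\int uf\,dy\,ds|\leq C\|\theta\|\,\|f\|_{C^2}$ for all smooth $f$ supported in $U$. If $\theta$ is monotone, then $\int_U|u|\,dy\,ds\leq C\eps\|\theta\|$.
\end{lma}
\begin{proof}
Put $\ell=n-1$. Let $j:\R^n\to\R^{n+\ell}$ be the transpose of the map $(x,v)\to x+(v,0)$, so that $h_{jA}(x,v)=h_A(x+(v,0))$. If $M$ is a convex body in $\R^{n+\ell}$, Fubini's theorem gives
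$$
|M+jA|=c\int|M_z+A|\,dz,
$$
where $M_z=j^{-1}(M-z)$ and $z$ runs through the projection of $M$ on the orthogonal complement of $j(\R^n)$. Take $A=\sum\lambda_mA^i_m$, with the bodies from (\ref{finitesum}), and compare the coefficients of $\lambda_1\cdots\lambda_k$. We find
$$
\sum c_iV(M[p+\ell],jA_1^i,\dots,jA_k^i)=c'\int\theta(M_z)\,dz.
$$
By polarization it follows that
\be\label{pushforward}
\Big|\sum c_iV(M_1,\dots,M_{p+\ell},jA_1^i,\dots,jA_k^i)\Big|\leq C\|\theta\|
\ee
when all the bodies $M_m$ lie in a fixed ball.

We let $p$ of them equal $K\times\{0\}$ and compute in the chart $x_n=1$ of $\R^{n+\ell}$, with coordinates $(y,v)$. These $p$ bodies and the $jA^i_m$ together give the form
$$
\Theta=\sigma^*\Omega_\theta\w\omega_K^p(y),\qquad \sigma(y,v)=y+v.
$$
It is strong, of bidegree $(\ell+1,\ell+1)$ on $\R^{2\ell}$. Now make the linear change of variables $v=\eps s$. In $\sigma^*\Omega_\theta$ each $dy_i$ is replaced by $dy_i+\eps\,ds_i$ and each $d\eta_i$ by $d\eta_i+\eps\,\dhash s_i$. Hence the functions $u$ in the lemma are, up to sign, the coefficients of $\Theta$ in the variables $(y,s)$. Notice also that the superintegral of a form in $(y,s)$ is $\eps^\ell$ times its superintegral in $(y,v)$.

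Consider
$$
q(x,v)=(|x|^2+|v|^2)^{1/2}+(\eps^2x_n^2+|v|^2)^{1/2},
$$
the support function of a body of bounded size. In the chart the second term is $\eps(1+|s|^2)^{1/2}$. Therefore, on a fixed neighbourhood $U'$ of $U$,
\be\label{lowerbound}
\ddhash q\geq c\,\eps\beta,
\ee
where $\beta$ is the Euclidean K\"ahler form in $(y,s)$. Let $f(y,s)$ have compact support in $U'$, and extend it 1-homogeneously to $\R^{n+\ell}$, by zero outside the cone over $U'$. By (\ref{lowerbound}), $\eps f+C\|f\|_{C^2}\,q$ is convex. So $\eps f$ is a difference of support functions of bodies of size at most $C\|f\|_{C^2}$. We insert $\ell$ such functions in (\ref{pushforward}) and use (\ref{localvolume}) in $\R^{n+\ell}$. The powers of $\eps$ cancel when we pass to the variables $(y,s)$, and we get
$$
\Big|\int_{(y,s)}f_1\,\ddhash f_2\w\dots\w\ddhash f_\ell\w\Theta\Big|\leq C\|\theta\|\prod\|f_m\|_{C^2}.
$$
Take $f_2,\dots,f_\ell$ equal to quadratic polynomials near $U$. Since $\Theta$ is strong, each of its coefficients is a fixed linear combination of the resulting products. This proves the first claim.

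If $\theta$ is monotone, $\Omega_\theta$ and hence $\Theta$ are weakly positive, so it is enough to estimate the trace of $\Theta$. Let $\rho(y,v)\geq0$ be a fixed test function which equals 1 when $|y|\leq r$ and $|v|\leq r^2$. By (\ref{lowerbound}), (\ref{localvolume}) and (\ref{pushforward}),
$$
\int_U\beta^{\ell-1}\w\Theta\leq C\eps^{1-\ell}\eps^\ell\int_{(y,v)}\rho\,(\ddhash q)^{\ell-1}\w\Theta\leq C\eps\|\theta\|.
$$
\end{proof}

\begin{prop}\label{poissonestimate}
Let $E\in\PP^m$, $m\geq1$, have values in the tangential forms, and let $\psi$ lie in a bounded subset of $C_c^\infty(\R^{n-1})$. Then for $0<t\leq1$
$$
\Big|\int_{\R^{n-1}}\psi\,(E\Omega_\theta)(t)\w\omega_K^p\Big|\leq Ct^{-m}\|\theta\|.
$$
If $\theta$ is monotone and $m\geq2$, then
$$
\int_{\R^{n-1}}|\psi\,(E\Omega_\theta)(t)\w\omega_K^p|\leq Ct^{1-m}\|\theta\|.
$$
\end{prop}
\begin{proof}
Any endomorphism of the space of tangential forms can be written uniquely as $\sum a_{IJ}\w\iota_I\iota_J^\#$, where the $a_{IJ}$ are tangential forms. Suppose it is the restriction of an element of $W_j$. Then only terms with $|I|+|J|\leq j$ occur. Indeed, moving all contractions in a word to the right does not increase the weight, and afterwards the words that contain $\iota_t$, $\iota_t^\#$, $dt$ or $d\tau$ can be discarded. Hence
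$$
\psi E\Omega_\theta=\sum a_{IJ}(t,y,D_y)\w\rho\,\iota_I\iota_J^\#\Omega_\theta,
$$
where $\rho$ is a fixed test function, and $a_{IJ}$ has compact support in $y$ and satisfies (\ref{symbol}) with $l=m-e$, $e=|I|+|J|$.

Split $a_{IJ}$ by a dyadic partition of unity into pieces where $1+|\zeta|$ is comparable to $\lambda=1,2,4,\dots$. The piece of frequency $\lambda$ gives the form
$$
\int b_\lambda(y,s)\w(\rho\,\iota_I\iota_J^\#\Omega_\theta)(y+s/\lambda)\,ds,
$$
where each Schwartz seminorm of $b_\lambda$ is at most $C\lambda^{m-e}(1+t\lambda)^{-M}$. Split again into pieces where $1+|s|$ is comparable to $2^i$, $i\geq0$, and replace $s$ by $2^is$. We arrive at integrals as in Lemma \ref{key} with $\eps=2^i/\lambda$. Only bounded $\eps$ occur, since $\psi$ and $\rho$ have compact support. The test functions have $C^2$-norm at most
$$
C4^{-i}\lambda^{m-e}(1+t\lambda)^{-M}.
$$
The lemma contributes the factor $\eps^{-e}\|\theta\|\leq\lambda^e\|\theta\|$. Summing over $i$ and $\lambda$ we get the bound
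$$
C\|\theta\|\sum_\lambda\lambda^m(1+t\lambda)^{-M}\leq Ct^{-m}\|\theta\|.
$$
For monotone $\theta$ we may put absolute values inside the integrals, and gain a factor $\eps=2^i/\lambda$.
\end{proof}

\section{Continuous and monotone valuations.}\label{proof}

We can now prove Theorem \ref{main}. Uniqueness follows from Proposition \ref{boundaryvalue} and Corollary \ref{unique}. By (\ref{apriori}) we have $\|H_\theta\|_N\leq C\|\theta\|$ for smooth $\theta$. Hence $\theta\to H_\theta$ extends to a bounded map from $\Val_p$ to $\HH_N$, still with $H_\theta^\circ=\Omega_\theta$. If $H_\theta$ is regular, then $\Omega_\theta$, and therefore $\theta$, is smooth. This proves (ii).

Fix $\chi$ and define bounded operators on $\Val_p$ by
$$
S_R\theta(K)=\int\chi_R\,\omega_K^p\w H_\theta.
$$
By Section \ref{existence}, $S_R\theta\to\theta$ in norm when $\theta$ is smooth. For (i) it is therefore enough to prove that
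\be\label{uniformbound}
\|S_R\theta\|\leq C\|\theta\|
\ee
for smooth $\theta$, with $C$ independent of $R\geq1$.

Let $\Gamma_\theta=\iota_t^\#\iota_tH_\theta$ be the last component of $H_\theta$ in a chart. By Theorem \ref{parametrix} and (\ref{apriori}),
\be\label{Gamma}
\Gamma_\theta=E\Omega_\theta+O(\|\Omega_\theta\|_*),\qquad E=\iota_t^\#\iota_tP\in\PP^2,
\ee
locally uniformly up to $t=0$. Let $X_a$ be a basis for the Lie algebra of $SO(n)$, acting on smooth valuations. By (\ref{homform}), $\Omega_{X_a\theta}=L_a\Omega_\theta$, where $L_a$ is the infinitesimal rotation of forms. In a chart $L_a$ is an even derivation of the superforms in $y$. It is thus a vector field plus a term in $W_1$, so $L_a\in\A^1$. The vector fields span at each point, so $\sum L_a^2$ has a scalar elliptic principal symbol and a parametrix $Y\in\A^{-2}$. Hence
$$
\Omega_\theta=\sum YL_a\,\Omega_{X_a\theta}+(\text{a smoothing operator})\,\Omega_\theta.
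$$
We insert this in (\ref{Gamma}). We also apply (\ref{Gamma}) to $X_a\theta$, noting that $\|L_a\Omega_\theta\|_*\leq C\|\theta\|$ since $\Omega_\theta$ is bounded as a distribution of order two. As $EYL_a\in\PP^1$ and $EL_a\in\PP^3$, Proposition \ref{poissonestimate} gives
\be\label{near}
\Big|\int\psi\,\Gamma_\theta(t)\w\omega_K^p\Big|\leq Ct^{-1}\Big(\|\theta\|+\sum\|X_a\theta\|\Big),
\ee
\be\label{far}
\Big|\int\psi\,\Gamma_{X_a\theta}(t)\w\omega_K^p\Big|\leq Ct^{-3}\|\theta\|.
\ee

Put $\eps=1/R$ and regularize $\theta$ at this scale,
$$
\theta'=\int\rho(s)\exp(\eps\,s\cdot X)\theta\,ds,
$$
where $\rho\geq0$ is smooth, with small support and integral 1. Then $\|\theta'\|+\eps\|X_a\theta'\|\leq C\|\theta\|$. Moreover,
$$
\theta=\theta'-\eps\sum X_a\theta_a,\qquad \theta_a=\int\!\!\int_0^1\rho(s)s_a\exp(u\eps\,s\cdot X)\theta\,du\,ds,
$$
and $\|\theta_a\|\leq C\|\theta\|$. We estimate the two parts by (\ref{slices}), using a partition of unity that consists of one function with compact support in $\R^n$ and finitely many functions in the charts. The first of these contributes $O(\|\theta\|)$ by (\ref{apriori}). On the supports of the others, the $y$-derivatives of $\chi_R$ are bounded uniformly in $t$ and $R$, while $\chi_R=0$ for $t<c\eps$ and $\chi_R=1$ for $t>C\eps$. Since $\theta'-S_R\theta'$ is the integral with $1-\chi_R$ in place of $\chi_R$, (\ref{near}) gives
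$$
\|\theta'-S_R\theta'\|\leq C\|\theta\|\Big(1+\eps^{-1}\int_0^{C\eps}dt\Big)\leq C'\|\theta\|.
$$
In the same way, (\ref{far}) gives
$$
\eps\|S_RX_a\theta_a\|\leq C\eps\|\theta\|\Big(1+\int_{c\eps}^\infty t^{-2}dt\Big)\leq C'\|\theta\|.
$$
This proves (\ref{uniformbound}), and with it (i).

The smooth case of (iii) was proved in Section \ref{existence}. If $\theta$ is smooth and monotone, (\ref{Gamma}) and the second part of Proposition \ref{poissonestimate} give
$$
\int|\psi\,\Gamma_\theta(t)\w\omega_K^p|\leq C\|\theta\|/t.
$$
Integrating against $t\,dt$ over $t<C/R$ we get the estimate in (iii). A general monotone $\theta$ is a limit in norm of smooth monotone valuations. Their harmonic forms converge locally uniformly, and the estimate persists by Fatou's lemma. The proof of Theorem \ref{main} is complete.

\section{The Hodge-Riemann form and two counterexamples.}\label{last}

\subsection{The Hodge-Riemann form}
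Let $L$ be the body with $h_L=\Phi(0,\cdot)$. Any smoothly bounded $L$ of positive curvature occurs, up to translation: take $\phi=(1+h_L^2)^{1/2}$, smoothed near the origin. Let $\LL$ be the operator that replaces one copy of $K$ in (\ref{finitesum}) by $L$, so that $\LL\theta(K)$ is the derivative of $\theta(K+sL)/p$ at $s=0$. The bijectivity and the positivity in the next corollary are special cases of the main theorem of \cite{BKW}, which we have not used.

\begin{cor}\label{HR}
Let $1\leq k\leq n/2$. Then $\LL^{n-2k}$ maps the smooth valuations of degree $n-k$ bijectively onto those of degree $k$. If $\theta$ is given by (\ref{finitesum}) and $\LL^{n-2k+1}\theta=0$, then
$$
(-1)^k\sum c_ic_jV(A^i_1,\dots,A^i_k,A^j_1,\dots,A^j_k,L[n-2k])=\frac{(n-2k)!}{n!}\,\|H_\theta\|^2_{L^2(\omega)}.
$$
\end{cor}
\begin{proof}
By the K\"ahler identities, multiplication by $\omega$ and its adjoint $\Lambda$ preserve the common kernel of $d$, $\dhash$ and their adjoints. They also preserve strong forms, and hence act on harmonic forms. Comparing boundary values we get $H_{\LL\theta}=\omega\w H_\theta$. (In bidegree $(n,n)$ one compares the integrals instead, using Lemma \ref{cohomological}.) The first claim now follows from the pointwise hard Lefschetz theorem. In the second, $H_\theta$ is primitive, so
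$$
(n-2k)!*H_\theta=(-1)^k\omega^{n-2k}\w H_\theta.
$$
By Lemma \ref{cohomological} we may compute $\int H_\theta^2\w\omega^{n-2k}$ with $H_\theta$ replaced by the form $\Omega$ from the proof of Theorem \ref{smoothcase}. This gives the mixed volumes.
\end{proof}

\subsection{Metrics that degenerate at infinity}

\begin{prop}\label{degenerate}
There is a regular $\phi$, with positive definite Hessian on $\R^n$, such that no intrinsic volume of degree $0<p<n$ has a harmonic representative.
\end{prop}
\begin{proof}
In the half ball $t\geq0$, $|(t,y)|\leq1/2$ consider
$$
\Phi_1=t^2/(1-|y|^2)^{1/2},\qquad \Phi_2=M\big((1+t^2+|y|^2)^{1/2}-11/10\big).
$$
Both have positive definite Hessian for $t>0$, the first since its denominator has negative definite Hessian. For large $M$ their regularized maximum equals $\Phi_1$ near the origin and $\Phi_2$ near $|(t,y)|=1/2$. Extend it 1-homogeneously to a cone, and by $M(|(x_0,x)|-11x_n/10)$ outside the cone. This defines $\Phi$, and $\phi=\Phi(1,\cdot)$ is regular.

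Suppose $\Omega$ is harmonic and represents the valuation with $\Omega_\theta=(\ddhash|x|)^k$. Then $\Omega\w\omega^p$ is harmonic of top degree, so it equals $c\,\omega^n$ for a constant $c$. Near the origin of the chart $F_R^*\omega=R^{-2}\omega$, so there
$$
F_R^*\Omega\w\omega^p=cR^{-2k}\omega^n.
$$
By Proposition \ref{boundaryvalue} we get $(\ddhash|x|)^k\w\omega^p=0$ in the limit. But this form is strictly positive for $t>0$.
\end{proof}

\subsection{Improper integrals are needed}

\begin{prop}
For any admissible $\phi$ there are $\theta\in\Val_{n-1}$ and $K$ such that $\omega_K^{n-1}\w H_\theta$ has infinite mass.
\end{prop}
\begin{proof}
Let $K$ be a cube of dimension $n-1$ in $\{x_n=0\}$. In the chart, $\omega_K^{n-1}$ is then a point mass at $y=0$. If the mass were finite for all $\theta$, the uniform boundedness principle and (\ref{slices}) would give
$$
\int_0^1t\,|\Gamma_\theta(t,0)|\,dt\leq C\|\theta\|.
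$$
For $f\in C_c^\infty(\R^{n-1})$ and $\lambda\geq1$, consider the smooth valuation $M\to\int_{\R^{n-1}}f(\lambda y)\,\omega_M^{n-1}$. Its norm is at most $C\sup|f|$ for large $\lambda$, and its boundary form is $\ddhash(f(\lambda y))$. In the proof of Theorem \ref{parametrix}, the principal symbol of $G$ maps $\mu\w\mu^\#$ to its tangential part, which is the symbol of $\ddhash$. Hence $E\ddhash$ has leading symbol $\kappa^2e^{-t\kappa}$. By (\ref{Gamma}), $\lambda^{-2}\Gamma_\theta(t/\lambda,0)\to u''(t)$ as $\lambda\to\infty$, where
$$
u(t)=\int\varpi(s)f(ts)\,ds
$$
and $\varpi$ is the Poisson kernel of $\sum g^{ab}(0,0)\partial_a\partial_b$, a probability density. Fatou's lemma gives $\int_0^\infty t|u''|dt\leq C\sup|f|$. By bounded pointwise limits this extends to $f=|y|^{i\gamma}$ with $\gamma$ real. But then $u=c_\gamma t^{i\gamma}$, with $c_\gamma\neq0$ for small $\gamma\neq0$, and the integral diverges.
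\end{proof}

\end{document}
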